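# Electron-mediated interactions and the ground state energy of dense Coulomb matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study neutral matter made of nonrelativistic electrons and classical point nuclei, in the thermodynamic limit and with the nuclear positions optimized. We determine the ground state energy per electron at high density, up to an error that tends to zero. It is the sum of the energy of the quantum electron gas, the ground state energy of classical jellium, and a negative constant that comes from the interaction between nuclei mediated by the Fermi sea. This proves the nonrelativistic expansion of Abrikosov and Salpeter through constant order. No crystallization is assumed, and the last constant is given by a variational problem over the ground states of classical jellium.

## 1. Introduction

Under strong compression, atoms lose their identity. The electrons form a degenerate Fermi gas, and the nuclei are expected to arrange themselves as point charges do in a rigid neutralizing background. This is the standard description of white dwarf interiors and of metallic hydrogen. The background is not quite rigid, however. Each nucleus polarizes the Fermi sea, and the polarization acts on the other nuclei.

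Abrikosov [1] and Salpeter [22] turned this picture into a high-density expansion. Its terms are the kinetic, exchange and correlation energies of the electrons, the Madelung energy of the nuclei, and a screening correction. With the Lindhard function as response, the last term is the band-structure energy of simple metals [13]. These calculations prescribe a lattice and rely on perturbation theory. Our purpose is to derive the expansion from the Schrödinger Hamiltonian, with no assumption on the nuclei.

### 1.1. The model

Fix an integer $Z\ge1$. We consider $N$ spin-½ electrons and $N/Z$ static nuclei of charge $Z$ in a cube, at electron density $\rho$. In atomic units the Fermi momentum is $k_F=(3\pi^2\rho)^{1/3}$. We measure lengths in units of $1/k_F$ and energies in units of $k_F^2/2$. The cube $\Omega$ then has volume $V=L^3=N/\rho_0$, with $\rho_0=1/(3\pi^2)$, and the Hamiltonian is
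$$H(X)=T+\alpha\Big(\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i,j}\frac Z{|x_i-X_j|}+\sum_{i<j}\frac{Z^2}{|X_i-X_j|}\Big),\qquad \alpha=\frac2{k_F}.$$
Here $T=-\sum_i\Delta_i$ has Dirichlet boundary conditions. High density means small $\alpha$. We denote by $e_-(\alpha)$ and $e_+(\alpha)$ the lower and upper limits of
$$V^{-1}\inf_{X\in\Omega^{N/Z}}\inf\sigma(H(X))$$
as $N\to\infty$ through multiples of $2Z$. Two simpler systems enter the result.

*Quantum jellium.* Replacing the nuclei by the charge density $\rho_01_\Omega$ gives the operator $H_{\rm jel}$, with limiting energy per volume $e_{\rm jel}(\alpha)$. Let $v(k)=4\pi/k^2$, $\lambda_{k,p}=|p+k|^2-p^2$ and $\mathcal L(k)=\{p:|p|\le1<|p+k|\}$. The Lindhard function is
$$\chi(k,t)=4\int_{\mathcal L(k)}\frac{\lambda_{k,p}}{\lambda_{k,p}^2+t^2}\frac{dp}{(2\pi)^3},\qquad \chi(k)=\chi(k,0).$$
Its static value $\chi(k)$ is positive, continuous and bounded for $k\neq0$, and tends to zero at infinity. Put
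$$e_{\rm ring}(\alpha)=\int\frac{dk}{(2\pi)^3}\int_0^\infty\frac{dt}{2\pi}\big[\log(1+\alpha v\chi(k,t))-\alpha v\chi(k,t)\big],$$
$$e_{2x}=\int\frac{dk}{(2\pi)^9}\iint_{\mathcal L(k)^2}\frac{v(k)\,v(p+q+k)}{\lambda_{k,p}+\lambda_{k,q}}\,dp\,dq .$$
One has $e_{\rm ring}=O(\alpha^2\log\alpha)$ [10] and $6\pi^2e_{2x}=\frac{\log2}6-\frac{3\zeta(3)}{4\pi^2}$ [20]. The theorem of Chen, Ma and Zhao [4, Theorem 1.1] states, in our units, that
$$e_{\rm jel}(\alpha)=e_{\rm GB}(\alpha)+o(\alpha^2),\qquad e_{\rm GB}(\alpha)=\tfrac35\rho_0-\frac{\alpha}{4\pi^3}+e_{\rm ring}(\alpha)+\alpha^2e_{2x}.\tag{1.1}$$

*Classical jellium.* A *crystal* is a set $X$ of $n$ points on a flat torus $\mathbb T$ of volume $V=Zn/\rho_0$. Let $G$ be the periodic Coulomb potential with mean zero. Set $\nu=Z\sum_j\delta_{X_j}$ and $\varphi_X=G*\nu$. The Madelung energy per volume is
$$\mathcal M(X)=\frac{Z^2}V\Big(\sum_{i<j}G(X_i-X_j)+\frac n2\lim_{x\to0}\big(G(x)-|x|^{-1}\big)\Big).$$
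By [15, Theorem 1], its minimum on a cubic torus converges as $V\to\infty$ to
$$\mathfrak m=e_WZ^{2/3}\rho_0^{4/3},\tag{1.2}$$
where $e_W$ is the ground state energy of classical jellium at unit charge and density. Passing to a finite cover of the torus does not change $\mathcal M$, and every lattice is a limit of lattices with a cubic sublattice. Hence $\mathcal M(X)\ge\mathfrak m$ for all crystals.

The thermodynamic limit of Coulomb matter has been studied since Lieb and Lebowitz [16]; see also [7, 12]. High-density asymptotics, in contrast, have been proved for jellium. Graf and Solovej [11] obtained the exchange term. The correlation energy was found in a mean-field regime in [5] and in the thermodynamic limit in [4]; see also [2, 19]. For matter with optimized point nuclei, we know of no earlier proof even of the Madelung term.

### 1.2. Main results

Let $d(x)$ be the distance from $x$ to the nearest nucleus. A crystal is *$M$-regular* if its points and their periodic images are at least $1/M$ apart and $|\varphi_X|\le M(1+1/d)$. A *ground sequence* is a sequence of crystals $X^{(j)}$ on cubic tori that are $M$-regular for a common $M$ and satisfy $\mathcal M(X^{(j)})\to\mathfrak m$. Minimizers on large cubic tori form such a sequence, by Lemma 4.2 below.

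With $\hat\varphi_X(k)=V^{-1}\int\varphi_Xe^{-ikx}dx$, define
$$\mathcal Q_\kappa(X)=\frac12\sum_{|k|\ge\kappa}\chi(k)|\hat\varphi_X(k)|^2,\qquad \mathfrak s=\sup_{\text{ground sequences}}\ \sup_{\kappa>0}\ \limsup_{j\to\infty}\mathcal Q_\kappa(X^{(j)}).$$

**Theorem 1.** *For every $Z\ge1$ one has $0<\mathfrak s<\infty$, and as $\alpha\to0$,*
$$e_\pm(\alpha)=e_{\rm jel}(\alpha)+\alpha\,\mathfrak m-\alpha^2\mathfrak s+o(\alpha^2).$$

Multiplying by $2/(\alpha^2\rho_0)$ and inserting the expansion of (1.1) given in [4], we obtain the familiar form. Put $r_s=(3/4\pi\rho)^{1/3}$.

**Corollary 1.1.** *As $\rho\to\infty$, the ground state energy per electron in Hartree units is*
$$\frac3{10}k_F^2-\frac{3}{4\pi}k_F+e_WZ^{2/3}\rho^{1/3}+\frac{1-\log2}{\pi^2}\log r_s+C_{\rm GB}-6\pi^2\mathfrak s+o(1),$$
*where $C_{\rm GB}\approx-0.0469$ is the Gell-Mann–Brueckner constant.*

**Remarks.**

- For a Bravais lattice with dual $\Gamma^*$, one has $6\pi^2\mathcal Q_\kappa=\frac{16}3\sum_{k\in\Gamma^*\setminus0}\chi(k)|k|^{-4}$ for small $\kappa$. This is the usual band-structure energy. Replacing $\chi(k)$ by $\chi(0^+)$ gives a Thomas–Fermi correction proportional to $Z^{4/3}$, as in [22].
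- The body-centred cubic lattice minimizes $\mathcal M$ among lattices [18], and Wigner's conjecture says that it attains $\mathfrak m$. We do not settle this conjecture, which is why $e_W$ and $\mathfrak s$ are defined variationally. If classical jellium has several ground states, the one with the largest screening energy determines $\mathfrak s$.
- We obtain no rate for the error term.

### 1.3. Origin of the mediated interaction

Consider a potential that creates and annihilates particle–hole pairs. Completing the square with the excitation energy bounds its effect from below by a sum of inverse pair energies, which is $\chi$. Cárdenas, Miller, Mitrouskas and Pavlović [3] used such an operator square, followed by normal ordering, to extract a fermion-mediated potential at fixed volume. We need one square for both the mediated interaction and the electron correlations. For the correlations we use the cubic squares and the matrix square root of Christiansen, Hainzl and Nam [5]. Related squares appear in [4, 19].

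The main difficulty is that the nuclei can follow a long-wavelength modulation of the electron density. Such a modulation costs no electrostatic energy, and (1.1) gives no information about it. We deal with this in two steps.

1. We bound the electronic energy from below for *every* density. All the density fluctuations that are not treated as pairs enter the square as a shift, so they need not be small. At constant density, this bound reduces to the known lower bound of [4].
2. We show that classical jellium gains nothing to first order from a slowly varying background. The reason is that its ground states have a bounded potential and a nearly constant local stress.

**Organization of the proof.** Section 2 sets up the notation. Section 3 deduces Theorem 1 from three propositions, and Section 4 contains auxiliary estimates. The two propositions on the electrons are proved in Section 5, and the one on the nuclei in Section 6.

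**Convention.** Constants $C,c>0$ may depend on $Z$, but not on $\alpha$ or $V$. The volume is always taken large depending on $\alpha$. On a torus, $\operatorname{av}f=V^{-1}\int f$, and the norms $\|f\|_p$ and Fourier coefficients of functions refer to this average. For convolution kernels, the hat denotes the Fourier transform on $\mathbb R^3$, and periodization is understood. We use the Lieb–Thirring and Lieb–Oxford inequalities and the stability of matter and of jellium; see [17].

## 2. Second quantization

Our parameters are
$$\ell=\log\tfrac1\alpha,\quad r=\alpha^{1/100},\quad \delta=\alpha^{2/3},\quad k_0=r\sqrt\alpha,\quad s_1=\alpha^{-2/5},\quad s_2=\alpha^{-2},\quad \Lambda=\ell^7 .$$

### 2.1. Decomposition of the Coulomb potential

We use a smooth version of the decomposition of Fefferman and de la Llave [8]. Choose a radial Schwartz function $\vartheta\ge0$ with $\hat\vartheta$ supported in the unit ball, and put $f_{s,z}=\vartheta((\cdot-z)/s)$. With the right normalization of $\vartheta$,
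$$\frac1{|x|}=\int_0^\infty w_s(x)\frac{ds}{s^5},\qquad w_s(x-y)=\int f_{s,z}(x)f_{s,z}(y)\,dz .$$
Here $\hat w_s(k)=s^6\hat\vartheta(sk)^2$ and $w_s(0)=Cs^3$. Write $v_{a,b}=\int_a^bw_s\,s^{-5}ds$.

For an $N$-electron state $\Psi$ with density $\rho_\Psi$ on a cubic torus, the truncated indirect energy is
$$\mathcal I(\Psi)=\Big\langle\sum_{i<j}v_{0,s_2}(x_i-x_j)\Big\rangle-\frac12\iint v_{0,s_2}(x-y)\rho_\Psi(x)\rho_\Psi(y)\,dx\,dy=\frac12\int_0^{s_2}I_s\frac{ds}{s^5},$$
where
$$I_s=\int\big(\operatorname{Var}d\Gamma(f_{s,z})-\langle d\Gamma(f_{s,z}^2)\rangle\big)dz .$$

### 2.2. Particles and holes

An index $p$ stands for a momentum and a spin. Put $c_p=a_p$ for $|p|>1$ (particles) and $c_p=a_p^*$ for $|p|\le1$ (holes). The field operator splits as $c_+(x)+c_-^*(x)$, and $\rho_\pm$ denote the densities of particles and holes. Let
$$e_p=|p^2-1|,\qquad K=\sum_pe_pc_p^*c_p,\qquad\mathcal N=\sum_pc_p^*c_p .$$
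For $N=\rho_0V$ we have $T=K+\frac35\rho_0V+o(V)$.

A mode is *active* if $e_p\ge\delta$. The number $\mathcal N_a$ of active excitations satisfies $\mathcal N_a\le K/\delta$. Let $L_k$ be the set of pairs $i=(p,q)$ of an active particle and an active hole with equal spin and $p-q=k$. For such a pair put $\lambda_i=e_p+e_q$, $\pi_i=c_qc_p$ and $\bar i=(-p,-q)$. We define
$$\Pi_{k,i}=\pi_i^*+\pi_{\bar i},\qquad \Pi_k=\sum_{i\in L_k}\Pi_{k,i},\qquad\chi_k(t)=\frac2V\sum_{i\in L_k}\frac{\lambda_i}{\lambda_i^2+t^2}.$$
Thus $\Pi_k$ is the part of $\rho_k=d\Gamma(e^{ikx})$ that creates or annihilates active pairs. As $V\to\infty$, the Riemann sum $\chi_k(t)$ converges to a function bounded by $\chi(k,t)$.

Finally, put $u^2=\alpha^2+\langle K\rangle/V$. A term is *negligible* if it is bounded by $C\alpha^cu^2V$ for some $c>0$. Terms that are $o(V)$ at fixed $\alpha$ are negligible, and so is a negligible term multiplied by a power of $\ell$.

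## 3. Proof of Theorem 1

Let $F(t)=t^2$ for $|t|\le1$ and $F(t)=\frac65|t|^{5/3}-\frac15$ otherwise. This is a convex $C^1$ function. Let $\mathcal B$ be the set of real $\phi$ on the torus with $\|\phi\|_\infty\le\alpha\Lambda^2$ and Fourier support in $r\le|k|\le2\Lambda$. Put
$$\mathcal J(b)=\sup_{\phi\in\mathcal B}\Big(\operatorname{av}(\phi b)-\frac{1+\ell^{-1}}2\sum_k\chi(k)|\hat\phi(k)|^2\Big)\ge0 .$$
The energy and potential of a crystal in the background $\rho_0+b-\operatorname{av}b$ are
$$\mathcal M(X,b)=\mathcal M(X)-\operatorname{av}(b\varphi_X)+\tfrac12\operatorname{av}(b\,G*b),\qquad\varphi_{X,b}=\varphi_X-G*b .$$
They satisfy
$$\mathcal M(X,b+b')=\mathcal M(X,b)-\operatorname{av}(b'\varphi_{X,b})+\tfrac12\operatorname{av}(b'\,G*b').\tag{3.1}$$

**Proposition 3.1.** *Let $X$ be an $M$-regular crystal on a cubic torus. Then*
$$e_+(\alpha)\le e_{\rm jel}(\alpha)+\alpha\mathcal M(X)-\alpha^2\mathcal Q_\kappa(X)+o(\alpha^2),$$
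*where the error is uniform in $X$ for fixed $M$ and $\kappa$.*

**Proposition 3.2.** *Uniformly over states $\Psi$ of $\rho_0V$ electrons on a large cubic torus, with $b=\rho_\Psi-\rho_0$,*
$$V^{-1}\big(\langle T\rangle+\alpha\mathcal I(\Psi)\big)\ge e_{\rm GB}(\alpha)+\ell^{-5}\operatorname{av}F(b)+\mathcal J(b)-o(\alpha^2).$$

**Proposition 3.3.** *Uniformly over crystals $X$ on a large cubic torus and $b\in L^{5/3}$ with mean zero,*
$$\alpha\mathcal M(X,b)+\ell^{-6}\operatorname{av}F(b)+\mathcal J(b)\ge\alpha\mathfrak m-\alpha^2\min(\mathfrak s,C)-o(\alpha^2).$$

*Proof of Theorem 1.* **First step: upper bound.** Given a ground sequence and $\kappa>0$, choose $j=j(\alpha)$ such that $\mathcal M(X^{(j)})\le\mathfrak m+\alpha^2$ and $\mathcal Q_\kappa(X^{(j)})$ is within $\alpha$ of its upper limit. Proposition 3.1 gives
$$\limsup_{\alpha\to0}\alpha^{-2}(e_+-e_{\rm jel}-\alpha\mathfrak m)\le-\mathfrak s .$$

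**Second step: lower bound.** Take an almost minimizing pair $(X,\Psi)$. By stability of matter, its kinetic and Coulomb energies are $O(V)$. A contraction by the factor $1-L^{-1/2}$ therefore changes the energy by $o(V)$.

The kernel $v_{s_2,\infty}$ is positive definite and has value $C/s_2$ at the origin. Removing it from all interactions gives a lower bound, up to $C\alpha V/s_2$. The remaining kernel decays rapidly, so we may periodize it with period $L$ at a cost $o(V)$. The interaction is now $\mathcal I(\Psi)$ plus the energy of the charge $\nu-\rho_\Psi$, without the self-energies of the nuclei.

We have $\hat v_{0,s_2}=v$ for $|k|\ge1/s_2$, and $\hat v_{0,s_2}\ge cs_2^2$ otherwise. Let $b'$ be the part of $\nu-\rho_\Psi$ with $|k|<1/s_2$. The energy of $\nu-\rho_\Psi$ per volume is then at least
$$\mathcal M(X,b+b')+cs_2^2\|b'\|_2^2-C/s_2 .$$
Moreover $\mathcal J(b+b')=\mathcal J(b)$ and $F(b+b')\le CF(b)+Cb'^2$. Apply Proposition 3.2 to $\Psi$ and Proposition 3.3 to $(X,b+b')$. This gives
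$$e_-\ge e_{\rm GB}+\alpha\mathfrak m-\alpha^2\min(\mathfrak s,C)-o(\alpha^2).$$
Together with (1.1) and the first step, we obtain $\mathfrak s\le C$ and the expansion.

**Third step: positivity.** Let $X$ be $M$-regular. Choose a radial $h\in C_c^\infty(B_{1/M})$ with $h(0)=1$ and $\int h=0$. Then
$$Z\rho_0=\operatorname{av}(\nu\,h*\nu)=\sum_{k\ne0}\hat h(k)v(k)^{-2}|\hat\varphi_X(k)|^2\le C_M\big(\mathcal Q_\kappa(X)+\kappa^4\big).$$
Taking $\kappa$ small shows that $\mathfrak s>0$. ∎

## 4. Auxiliary estimates

### 4.1. Operator estimates

For $|h|\le1$ let $c_h(x)=V^{-1/2}\sum_ph(p)e^{\pm ipx}c_p$, with the spin fixed. Part (c) below is a weak form of the positive-density Lieb–Thirring inequality [9].

**Lemma 4.1.** *The following bounds hold.*

(a) $\langle\mathcal N\rangle\le C(u+u^2)V$ *and* $\operatorname{av}F(\rho_++\rho_-)\le Cu^2$.

(b) *If $h$ is supported on holes, then $\int\|c_h(x)c_{h'}(x+y)\Psi\|^2dx\le C\ell^2u^2V$ for all $h'$ and $y$.*

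(c) $\operatorname{av}F(\rho_\Psi-\rho_0)\le C\ell^2u^2$.

*Proof.* There are at most $n(E)V$ modes with $e_p\le E$, where $n(E)=C(\alpha+E+E^{3/2})$. Splitting at $E=\min(u,1)$ gives the bound on $\mathcal N$. Rumin's argument [21] consists of writing $e_p=\int_0^\infty1(e_p>E)\,dE$ and using the triangle inequality. It gives
$$\langle K\rangle\ge\int dx\int_0^\infty\Big(\sqrt{\rho_++\rho_-}-\sqrt{n(E)}\Big)_+^2dE ,$$
which implies the second bound in (a).

For (b), divide the modes into $O(\ell)$ classes with dyadic scales $\alpha\le E\le1$. The classes are $e_p\le\alpha$, the dyadic shells up to $1$, and $e_p>1$, which has scale $1$. A field in a class of scale $E$ satisfies $\int\|c(x)\Psi\|^2dx\le Cu^2V/E$. Except in the last class, which contains no holes, it also satisfies $\|c(x)\|^2\le CE$. A product of two fields with scales $E\le E'$ thus contributes at most $C(E/E')u^2V$. Summing the square roots proves (b).

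Finally, $\rho_\Psi-\rho_0=\rho_+-\rho_-+2\operatorname{Re}\sum_{\rm spin}\langle c_-c_+\rangle+o(1)$, so (c) follows from (a) and (b). ∎

### 4.2. Regularity of classical minimizers

In this subsection the torus contains a ball of radius $10$ and satisfies $|G(x)-\operatorname{dist}(x,0)^{-1}|\le1$. This holds for large cubic tori and for sufficiently large dilates of any torus. The separation of the points below is an adaptation of an unpublished argument of Lieb, mentioned in [15].

**Lemma 4.2.** *Let $b\in L^{5/3}$ have mean zero, let $X$ minimize $\mathcal M(\cdot,b)$, and put $\varphi=\varphi_{X,b}$. Assume one of the following.*

(i) $|b|\le\rho_0/2$.

(ii) *$F'(b)=\gamma(\varphi+\mu)+h$ with constants $\gamma>0$ and $\mu$, and $\omega=\gamma+\|h\|_\infty$ is smaller than a suitable constant.*

*Then the points of $X$ are at least $c$ apart and $|\varphi|\le C(1+1/d)$. In case (ii), also $|b|\le C\omega(1+d^{-3/2})$.*

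*Proof.* Each $X_i$ is a global minimum of $\varphi_i=\varphi-ZG(\cdot-X_i)$. In particular $\varphi_i(X_i)\le\underline\varphi+Z$, where $\underline\varphi=\inf\varphi$. Put
$$\mathcal P(t)=\sup_x\int_{|x-y|\le t}\frac{(\rho_0+b(y))_+}{|x-y|}dy .$$
Let $m_i(t)$ be the mean of $\varphi_i$ on the sphere of radius $t$ about $X_i$. Minimality and Green's formula give
$$0\le m_i(t)-\varphi_i(X_i)\le\mathcal P(t)-Z\sum_{j\ne i}\big(|X_i-X_j|^{-1}-t^{-1}\big)_+ .$$
Fix a small constant $t_1$, and let $t\le t_1$ be maximal with $\mathcal P(8t)\le Z/(8t)$. Then the points are at least $4t$ apart, and $\varphi-\underline\varphi$ has mean at most $C/t$ on $B(X_i,2t)$.

In case (i) put $a=\underline\varphi$. In case (ii) put $a=\max(\underline\varphi,-\mu-A\omega/\gamma)$, where $A$ is a large constant and $(A+1)\omega\le\rho_0$. In both cases $\rho_0+b\ge0$ on $\{\varphi>a\}$. Hence $(\varphi-a)_+$ is subharmonic away from $X$.

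The mean value inequality bounds $(\varphi-a)_+$ by $C/t$ on the spheres $|x-X_i|=t$. Apply the maximum principle outside these spheres, and apply it to $(\varphi-a)_+-Z/|x-X_i|$ inside them. We obtain
$$\varphi\le a+C/t+Z/d .\tag{4.1}$$

In case (i), $\mathcal P(8t)\le Ct^2$. In case (ii), $\operatorname{av}b=0$ forces $\gamma(\underline\varphi+\mu)\le\omega$, and so $\gamma(a+\mu)\le\omega$. By (4.1), $b\le C\omega(1/t+1/d)^{3/2}$, and therefore $\mathcal P(8t)\le Ct^{1/2}$. If $t_1$ is small, maximality gives $t=t_1$ in both cases.

Suppose that $a>\underline\varphi$ in case (ii). Then $F'(b)\le-A\omega+C\omega(1+1/d)$, with $C$ independent of $A$. Since $(F')^{-1}(y)\le y/2+Cy_+^{3/2}$, this contradicts $\operatorname{av}b=0$ for large $A$. Hence $a=\underline\varphi$ in both cases, and in case (ii) we have $|\gamma(\underline\varphi+\mu)|\le A\omega$. The claims now follow from (4.1) and $\operatorname{av}\varphi=0$. ∎

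**Corollary 4.3.** *If $b_0,b_1$ have mean zero and are bounded by $\rho_0/2$, then*
$$\big|\min_X\mathcal M(X,b_1)-\min_X\mathcal M(X,b_0)\big|\le C\|b_1-b_0\|_2 .$$

*Proof.* Along the segment from $b_0$ to $b_1$, the minimum is the sum of a concave and a quadratic function. By (3.1), its derivative is almost everywhere $-\operatorname{av}((b_1-b_0)\varphi)$, where $\varphi$ is the potential of a minimizer. Lemma 4.2 gives $\|\varphi\|_2\le C$. ∎

## 5. Upper and lower bounds

### 5.1. The upper bound

*Proof of Proposition 3.1.* Let $l$ be the period of $X$ and put $\varphi_y=\varphi_X(\cdot-y)$. We will average over $y\in[0,l]^3$. Terms written $o(V)$ may depend on $X$ and $\alpha$, and are uniform in $y$.

**The nuclei.** We use the floating crystal with a boundary layer of [15]. Take one period of $X$, together with a background cube of side $l$ centred at its barycentre. This cell has no charge and no dipole moment. Fill $\Omega$ with its translates by $y+l\mathbb Z^3$, except for a boundary layer whose width is a fixed multiple of $l$.

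The background charge of the layer is a multiple of $Z$. By following a path through neighbouring boxes, cut it into pieces of charge $Z$ and bounded diameter. Place one nucleus in $\Omega$ near each piece, keeping all nuclei separated. Call the resulting configuration $X^y$.

Smear the nuclei over small disjoint balls, and mark the smeared quantities by a tilde. The smeared charge of a cell is the divergence of a compactly supported field with integral zero. Consequently $\tilde\nu-\rho_01_\Omega=\operatorname{div}P$, where $P$ is uniformly locally square integrable and vanishes far from $\Omega$. Away from the boundary, $P$ is periodic with mean zero, so there $P=-\nabla\tilde\varphi_y/4\pi+\operatorname{curl}\mathsf A$ with $\mathsf A$ periodic.

Let $\Theta$ be a smooth cutoff in $\Omega$ that equals one outside a layer of fixed width. The field $P+\nabla(\Theta\tilde\varphi_y)/4\pi-\operatorname{curl}(\Theta\mathsf A)$ is supported near the boundary. Hence the potential of $\tilde\nu-\rho_01_\Omega$ is $\Theta\tilde\varphi_y+\varphi''$, with $\int|\nabla\varphi''|^2=O(L^2)$.

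Let $\Psi$ be a state with $\langle H_{\rm jel}\rangle=O(V)$. By the Lieb–Thirring and Lieb–Oxford inequalities, $\int\rho_\Psi^{5/3}$ and the Coulomb energy of $\rho_\Psi-\rho_01_\Omega$ are $O(V)$. So $\varphi''$ and the boundary layer contribute $o(V)$. Undoing the smearing by Newton's theorem gives
$$\langle H(X^y)\rangle=\langle H_{\rm jel}\rangle-\alpha\int\Theta\varphi_y(\rho_\Psi-\rho_0)+\alpha\mathcal M(X)V+o(V).\tag{5.1}$$

**The electrons.** Let $\mathsf k$ be an anti-Hermitian operator with kernel in $C_c^\infty(\mathbb R^6)$, and let $\mathsf k_z$ be its translate by $z$. Define
$$a=\int_{\Omega'}\varphi_y(z)\mathsf k_z\,dz,\qquad A=d\Gamma(a),\qquad\Psi(t)=e^{tA}\Psi_0 .$$
Here $\Psi_0$ is a ground state of $H_{\rm jel}$, and $\Omega'$ is $\Omega$ without a layer wide enough that the kernel of $a$ is supported inside $\Omega\times\Omega$. Our trial state is $\Psi(\alpha)$. For the rest of the proof, constants may depend on $M$ and $\mathsf k$. The operators $a$, $\Delta a$ and $\varphi_ya$ are bounded by $C$.

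Write $H_{\rm jel}=T+\alpha W$. We claim that
$$\Big|\frac{d^2}{dt^2}\langle W\rangle_{\Psi(t)}\Big|\le CV\qquad(|t|\le1).\tag{5.2}$$
Split the $z$-integral into unit cubes, so that $a=\sum_{j\in\mathbb Z^3}a_j$. Each $a_j$ has a smooth kernel supported near $j$, with uniform bounds. We treat $v_{0,1}$ and $v_{1,\infty}$ separately.

For $v_{0,1}$, the background gives a bounded one-body potential. Each term in the double commutator of the pair interaction has the form $\int\psi_1^*(x)\,d\Gamma(\mathsf t_x)\,\psi_2(x)\,dx$. Here $\psi_1,\psi_2$ are field operators, possibly composed with $a$, and $\mathsf t_x$ is a product of $v_{0,1}(\cdot-x)$ with one or two factors $a$. The trace norm of $\mathsf t_x$ is bounded, because the local $L^2$ norms of $v_{0,1}$ are summable. These terms are therefore at most $CN$.

For $v_{1,\infty}$, the energy is a constant plus a multiple of $\|\mathsf E(t)\|^2$, where
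$$\mathsf E(t)=\hat v_{1,\infty}(k)^{1/2}\,e^{-tA}\Big(\rho_k-\rho_0\int_\Omega e^{ikx}dx\Big)e^{tA}\Psi_0$$
is a vector-valued function in $L^2(|k|\le1)$. The Berezin–Li–Yau bound $T\ge\frac35\rho_0V$ and (1.1) give $\langle W\rangle_{\Psi_0}\le0$. The short-range part of $W$ is at least $-CN$, so $\|\mathsf E(0)\|^2\le CV$. Next,
$$[\rho_k,A]=\sum_{|\beta|\ge1}\frac{(ik)^\beta}{\beta!}\sum_je^{ikj}\,d\Gamma\big([(x-j)^\beta,a_j]\big),$$
and the last operators have norm at most $C^{|\beta|}$. One power of $k$ cancels the singularity of $\hat v_{1,\infty}^{1/2}$. Parseval's identity in $j$ then gives $\|\mathsf E'\|^2\le CV$. The same argument applies to $\mathsf E''$, and (5.2) follows.

**The second-order term.** Since $\Psi_0$ is a ground state, $\langle H_{\rm jel}\rangle_{\Psi(t)}$ has no linear term. Also, $\int\Theta\varphi_y(\rho_{\Psi_0}-\rho_0)$ has $y$-average zero. Taylor's formula in (5.1) thus bounds the averaged energy per volume by
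$$e_{\rm jel}+\alpha\mathcal M(X)+\frac{\alpha^2}V\big\langle d\Gamma(O)\big\rangle_{\Psi_0}+C\alpha^3+o(1).$$
Here $O$ is the $y$-average of $\frac12[[-\Delta,a],a]-[\Theta\varphi_y,a]$. It is bounded and has finite range. Away from the boundary it is the Fourier multiplier
$$\sum_k|\hat\varphi_X(k)|^2\big(\lambda_{k,p}|\mathsf a(p+k,p)|^2-2\operatorname{Re}\mathsf a(p+k,p)\big),$$
where $\mathsf a(p',p)=\iint e^{-ip'x}\mathsf k(x,x')e^{ipx'}dx\,dx'$. The boundary contributes $o(V)$.

The momentum density of $\Psi_0$, normalized per volume and with respect to $dp/(2\pi)^3$, is at most $2$ and has mass $\rho_0$. By stability of jellium, its second moment is at most $\frac35\rho_0+C\alpha$. It therefore tends to $2\cdot1(|p|\le1)$ in $L^1$ as $\alpha\to0$. So, up to $o(1)$ uniformly in $X$, the coefficient of $\alpha^2$ is
$$\sum_k|\hat\varphi_X(k)|^2\,\Xi(k),\qquad \Xi(k)=2\int_{|p|\le1}\big(\lambda_{k,p}|\mathsf a|^2-2\operatorname{Re}\mathsf a\big)\frac{dp}{(2\pi)^3}.$$

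Choose
$$\mathsf a(p',p)=\frac{h_+(p')h_-(p)-h_+(p)h_-(p')}{|p'^2-p^2|},$$
with smooth cutoffs $0\le h_\pm\le1$ compactly supported outside and inside the Fermi ball. Then $\Xi\le0$. As $h_\pm\uparrow1$, the function $\Xi$ decreases to $-\chi/2$, uniformly on $|k|\ge\kappa$ by Dini's theorem. Approximating the corresponding Schwartz kernel by compactly supported ones changes $\Xi$ uniformly little. Since $\|\varphi_X\|_2\le C$, the proposition follows. ∎

### 5.2. The lower bound

Put $g'_k=\alpha\hat v_{r,s_1}(k)$ and $g_k''=\alpha\hat v_{s_1,s_2}(k)$, and define
$$g_k=(g_k'+g_k'')\,1(|k|\ge k_0),\qquad\omega_k=g_k''/(g_k'+g_k'').$$
Sums containing $g_k$ run over its support, which lies in $|k|\le1/r$. We have $g_k\le\alpha v(k)$, and $g_k/\alpha\to v(k)$ for each $k\neq0$ as $\alpha\to0$. Moreover
$$V^{-1}\sum_kg_k\le C\alpha/r,\qquad V^{-1}\sum_kg_k^2\le C\alpha^2/k_0 .\tag{5.3}$$

**Lemma 5.1.** *Up to negligible terms,*
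$$\alpha\mathcal I(\Psi)\ge-\frac{\alpha V}{4\pi^3}+\frac1{2V}\sum_kg_k\Big(\big\|\big(\Pi_k+\omega_k(\rho_k-\Pi_k-\langle\rho_k\rangle)\big)\Psi\big\|^2-|L_k|\Big).$$
*For $\phi\in\mathcal B$, the difference $\int\phi\rho_\Psi-\sum_k\hat\phi(k)\langle\Pi_k\rangle$ is negligible.*

*Proof.* **Scales $s\le s_1$.** Up to a constant, $d\Gamma(f_{s,z})=B+B^*+D$, where
$$B=\int f_{s,z}\,c_-c_+,\qquad D=D_+-D_-,\qquad D_\pm=\int f_{s,z}\,c_\pm^*c_\pm ,$$
with spins summed. For operators depending on $z$, write $\|B\|_*^2=\int\|B\Psi\|^2dz$. Lemma 4.1(b) gives
$$\|B\|_*^2\le Cs^6\ell^2u^2V.\tag{5.4}$$

Let $\Sigma_s(p)=V^{-1}\sum_{|q|\le1}\hat w_s(p-q)$, where $q$ has the spin of $p$. Momentum conservation gives $\int[B,D]\,dz=0$. With $\tilde D=D-\langle D\rangle$, normal ordering then yields
$$\begin{aligned}I_s={}&-\sum_{|p|\le1}\Sigma_s(p)-2\sum_p\Sigma_s(p)\big(\langle a_p^*a_p\rangle-1_{|p|\le1}\big)+\mathcal V\\&+\int\Big(2\operatorname{Re}\langle B^2\rangle+2\|B\Psi\|^2-\langle B+B^*\rangle^2+4\operatorname{Re}\langle B\Psi,\tilde D\Psi\rangle\Big)dz ,\end{aligned}\tag{5.5}$$
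where $\mathcal V=\int(\langle{:}D^2{:}\rangle-\langle D\rangle^2)\,dz$. We estimate these terms in turn.

*The one-body term.* As $V\to\infty$, the function $\int_0^{s_1}\Sigma_s\,s^{-5}ds$ converges uniformly to a radial function. This limit has Lipschitz constant at most $C\ell$, by the divergence theorem and $\hat v_{0,s_1}\le C\min(s_1^2,k^{-2})$. Its value at $|p|=1$ multiplies a particle number difference that is $o(V)$. The second sum in (5.5) therefore contributes at most $C\alpha\ell\langle K\rangle+o(V)$ to $\alpha\mathcal I$.

*The terms containing $D$.* Since $f_{s,z}$ is nonnegative and bounded,
$$\langle{:}D_\pm^2{:}\rangle-\langle D_\pm\rangle^2\ge-\min\big(\langle D_\pm\rangle^2,C\langle D_\pm\rangle\big).$$
The minimum is at most $C(s^5+s^6)F(\bar\rho_\pm)$, where $\bar\rho_\pm$ is the average of $\rho_\pm$ with weight $f_{s,z}$. Apply Jensen's inequality and Lemma 4.1(a), and bound $\int\langle D_+D_-\rangle dz$ by Lemma 4.1(b). This gives
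$$\mathcal V':=\mathcal V+C(s^5+s^6)\ell^2u^2V\ge0 .$$
Also $\|\tilde D\|_*^2\le\mathcal V'+Cs^3\langle\mathcal N\rangle$, and so
$$4\|B\|_*\|\tilde D\|_*\le\mathcal V'+4\|B\|_*^2+Cs^{3/2}\|B\|_*\langle\mathcal N\rangle^{1/2}.$$
Now integrate with $\alpha s^{-5}ds$ and use (5.4), together with $u+u^2\le2u^2/\alpha$. The errors so far are at most $C\ell^2(\alpha s_1^2+\sqrt{\alpha s_1})u^2V$, which is negligible.

*The pair term.* For $s\le r$, use $|\int\langle B^2\rangle dz|\le\|B\|_*\|B^*\|_*$ and $\|B^*\|_*^2\le\|B\|_*^2+Cs^3V$. The contribution is at most $C\ell^2r^{1/2}u^2V$.

For $r\le s\le s_1$, write $B=B_a+B_\delta$, where $B_a$ contains the active pairs. Both parts obey (5.4), and $\|B_\delta^*\|_*^2\le\|B_\delta\|_*^2+Cs^3\delta V$. Since $B^2-B_a^2=B_\delta(B+B_a)$, replacing $B$ by $B_a$ costs at most $C\ell^2(\alpha s_1^2+\sqrt{s_1\delta})u^2V$. Finally,
$$2\operatorname{Re}\int\langle B_a^2\rangle dz\ge\frac1V\sum_k\hat w_s(k)\big(\|\Pi_k\Psi\|^2-|L_k|\big)-2\|B_a\|_*^2 .$$

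**Scales $s\ge s_1$.** Here we use
$$I_s=V^{-1}\sum_k\hat w_s(k)\big(\|(\rho_k-\langle\rho_k\rangle)\Psi\|^2-N\big).$$
For each $k$, at most $C\delta V$ particle–hole pairs are not active. Hence
$$I_s\ge-\sum_{|p|\le1}\Sigma_s(p)+\frac1V\sum_k\hat w_s(k)\big(\|(\rho_k-\langle\rho_k\rangle)\Psi\|^2-|L_k|\big)-Cs^3\delta V .$$
The last term contributes $C\alpha\delta V/s_1=C\alpha^{2+1/15}V$.

**Conclusion.** The terms $-\sum\Sigma_s$ from all scales add up to at least the exchange energy $-\alpha V/4\pi^3-o(V)$. Dropping the modes $|k|<k_0$ costs at most $C\alpha k_0^2V$. Convexity of the squared norm combines the terms with $g'$ and $g''$, which proves the first claim.

For the second claim, let $\Gamma$ be the one-body density matrix minus the Fermi projection. Matrix elements between two active particles or two active holes contribute at most $\|\phi\|_\infty\langle\mathcal N_a\rangle$, which is negligible. It remains to treat the elements with an inactive index. The Pauli principle gives $\sum_{p'}|\Gamma_{pp'}|^2\le\langle c_p^*c_p\rangle$, so
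$$\sum_{p,p'}(\alpha+e_p+e_{p'})|\Gamma_{pp'}|^2\le Cu^2V .$$
For $r\le|k|\le2\Lambda$, the coordinates $p^2$ and $|p+k|^2$ give
$$\sum_{e_p<\delta}(\alpha+e_p+e_{p+k})^{-1}\le C\delta\ell V/r .$$
By Cauchy–Schwarz, these elements contribute at most $C\alpha\Lambda^2(\delta\ell/r)^{1/2}uV$. ∎

The next lemma is the completion of the square. Put $\eta=\ell^{-2}$ and $\tau=(1-\eta)/(1+\eta)$.

**Lemma 5.2.** *Let $\Delta_k=\omega_k(\rho_k-\Pi_k)+z_k$, with arbitrary numbers $z_k=\overline{z_{-k}}$. Up to negligible terms,*
$$(1-\eta)\langle K\rangle+\frac1{2V}\sum_kg_k\big(\|(\Pi_k+\Delta_k)\Psi\|^2-|L_k|\big)\ge\big(e_{\rm ring}+\alpha^2e_{2x}-o(\alpha^2)\big)V+\frac1{2V}\sum_k\frac{g_k\|\Delta_k\Psi\|^2}{1+g_k\chi_k(0)/\tau}.$$
*The errors are uniform in the $z_k$.*

*Proof.* Divide by $\tau$, and write $g_k$ for $g_k/\tau$ during the proof. The coefficient of $K$ is now $1+\eta$.

**The quadratic form.** Define
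$$Y_k(\lambda,\lambda')=\frac{2g_k}\pi\int_0^\infty\frac{t^2\,dt}{(1+g_k\chi_k(t))(\lambda^2+t^2)(\lambda'^2+t^2)},\qquad 0\le Y_k\le\frac{g_k}{\lambda+\lambda'},$$
$$\beta_k(\lambda)=\frac1V\Big(\sum_{j\in L_k}Y_k(\lambda,\lambda_j)\Pi_{k,j}+Y_k(\lambda,0)\Delta_k\Big).$$
Then $\beta_k(\lambda)^*=\beta_{-k}(\lambda)$.

Fix $k$, and let $\boldsymbol\lambda=\operatorname{diag}(\lambda_i)$ and $\mathbf 1=(1,\dots,1)^T$. Put
$$S=\boldsymbol\lambda^{-1/2}\big(\boldsymbol\lambda^2+2g_kV^{-1}\boldsymbol\lambda^{1/2}\mathbf 1\mathbf 1^T\boldsymbol\lambda^{1/2}\big)^{1/2}\boldsymbol\lambda^{-1/2},$$
so that $S\boldsymbol\lambda S=\boldsymbol\lambda+2g_kV^{-1}\mathbf 1\mathbf 1^T$. The resolvent integral for the square root and the rank-one resolvent formula give $S_{ij}=\delta_{ij}+2Y_k(\lambda_i,\lambda_j)/V$.

Let $\tilde g_k=g_k/(1+g_k\chi_k(0))$ and $y_j=2\tilde g_k/(V\lambda_j)$. From
$$\frac2V\sum_j\frac{t^2}{\lambda_j(\lambda_j^2+t^2)}=\chi_k(0)-\chi_k(t)$$
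we obtain $(Sy)_i=2Y_k(\lambda_i,0)/V$. Thus
$$2\beta_k(\lambda_i)+\Pi_{k,i}=\sum_jS_{ij}(\Pi_{k,j}+y_j\Delta_k).$$
Taking squared norms with weights $\lambda_i$, and using $\sum_jy_j=\tilde g_k\chi_k(0)$, gives
$$\sum_i\lambda_i\Big(\operatorname{Re}\langle\Pi_{k,i}^*\beta_k(\lambda_i)\rangle+\|\beta_k(\lambda_i)\Psi\|^2\Big)=\frac{g_k\|(\Pi_k+\Delta_k)\Psi\|^2-\tilde g_k\|\Delta_k\Psi\|^2}{2V}.\tag{5.6}$$
An integration by parts in $t$ also gives
$$\frac1V\sum_i\lambda_iY_k(\lambda_i,\lambda_i)-\frac{g_k|L_k|}{2V}=\int_0^\infty\big(\log(1+g_k\chi_k)-g_k\chi_k\big)\frac{dt}{2\pi}.\tag{5.7}$$

**The square.** If the modes $p$ and $j$, in either order, form a pair $i\in L_k$, put $\beta_{pj}=\beta_k(\lambda_i)^*$. For active $p$ let
$$d_p=\pm\sum_jc_j^*\beta_{pj},$$
with the plus sign for particles and the minus sign for holes. Expanding
$$\sum_pe_p\big(\|((1+\eta)c_p+d_p)\Psi\|^2+\|d_p^*\Psi\|^2\big)\ge0$$
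yields
$$(1+\eta)\langle K\rangle+2\operatorname{Re}\sum_pe_p\langle c_p^*d_p\rangle+\frac1{1+\eta}\sum_pe_p\langle\{d_p,d_p^*\}\rangle\ge0 .\tag{5.8}$$

By the symmetry $i\mapsto\bar i$, the middle term equals
$$\sum_{k,i}\lambda_i\operatorname{Re}\big\langle\Pi_{k,i}^*\beta_k(\lambda_i)-[\pi_i,\beta_k(\lambda_i)]\big\rangle .$$
For $i=(p,q)$, the commutator is $V^{-1}Y_k(\lambda_i,\lambda_i)(1-c_p^*c_p-c_q^*c_q)$. By (5.3), the occupation numbers contribute at most $C\alpha r^{-1}\langle\mathcal N_a\rangle$, which is negligible.

Put $\mathcal D=\sum_{k,i}\lambda_i\|\beta_k(\lambda_i)\Psi\|^2$. We will show that, up to negligible terms,
$$\sum_pe_p\langle\{d_p,d_p^*\}\rangle\le(1+\eta)\mathcal D-\big(e_{2x}-o(1)\big)\alpha^2V .\tag{5.9}$$

Assume this for the moment, and combine (5.6)–(5.9). The function $h(x)=x-\log(1+x)$ is increasing and satisfies $h(x/\tau)\le h(x)/\tau^2$. So the sum of (5.7) over $k$ is at least $\tau^{-2}e_{\rm ring}V-o(V)$. Since $\eta\,e_{\rm ring}=o(\alpha^2)$, the lemma follows.

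**Normal ordering.** Fix $p$, write $\beta_j=\beta_{pj}$, and put $\gamma_{lj}=[c_l,\beta_j]$, where $j$ and $l$ run over the partners of $p$. The anticommutation relations give
$$\{d_p,d_p^*\}=\sum_j\beta_j^*\beta_j+\sum_{j,l}\Big(c_j^*[\beta_j,\beta_l^*]c_l-2\operatorname{Re}\,c_j^*\beta_l^*\gamma_{lj}-\gamma_{jl}^*\gamma_{lj}\Big).\tag{5.10}$$
The first term, summed with weights $e_p$, gives $\mathcal D$.

Up to a constant, $\beta_{pj}=d\Gamma(M_{pj})$. The operator $M_{pj}$ shifts momentum by $\pm(p-j)$, and its matrix elements lie between $0$ and $g_{p-j}/(V(e_p+e_j))$. It is the sum of a multiple $M^0_{pj}$ of a plane wave and an operator that acts only on momenta of length at most $1+1/r$. Let a bar denote compression to momenta of length at most $3/r$.

The basic estimate is
$$\sum_pe_p\sum_q\Big\|\sum_ja^\#\big(\bar M_{pj}^{\,\flat}|q\rangle\big)c_j\Psi\Big\|^2\le\frac{C\alpha^2}{k_0r^3\delta}\langle\mathcal N_a\rangle\le C\alpha^{1/6-4/100}\langle K\rangle .\tag{5.11}$$
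Here $a^\#$ is $a$ or $a^*$, and $\bar M^\flat$ is $\bar M$, $\bar M^0$ or the adjoint of either.

To prove it, restrict $p$ to one spin, one side of the Fermi surface and a dyadic range $E\le e_p<2E$. We separate the variables in $Y_k(\lambda,\lambda')$ by two observations.

- The function $t^2/(\lambda'^2+t^2)$ is the Fourier transform of the probability measure $\frac t2e^{-t|\sigma|}d\sigma$.
- On $\lambda\ge E$, the function $(\lambda^2+t^2)^{-1}$ is the Fourier transform of a measure of total variation at most $C/(E^2+t^2)$. For $t\ge E$ this follows from the first observation. For $t<E$, cut the function off smoothly near $\lambda=0$, rescale by $E$ and use its $H^1$ norm.

Both $\lambda$ and $\lambda'$ are sums of two one-particle energies. Hence $\bar M^\flat_{pj}$ is a superposition, of total mass at most $C/E$, of operators
$$V^{-1}\mu(p-j)\,h_1(p)h_2(j)\;h_3\,e^{\pm i(p-j)x}h_4 .$$
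Here $|\mu(k)|\le g_k$ and $|h_n|\le1$. The function $h_2$ is supported on active modes, and $h_3,h_4$ are Fourier multipliers supported in the ball of radius $3/r$. The mixing measure does not depend on $p$ or $j$.

For one such operator, bound $h_1$ and $h_4$ by one, and extend the sums over $p,q$ to all momenta. Let $\check\mu(x)=V^{-1}\sum_k\mu(k)e^{\pm ikx}$, and let $a^\#_{h_3}(y)$ be the field built from $h_3$, whose norm squared is at most $Cr^{-3}$. Plancherel's theorem bounds the sum over $p,q$ by
$$\iint|\check\mu(x-y)|^2\,\|a^\#_{h_3}(y)c_{h_2}(x)\Psi\|^2dx\,dy\le Cr^{-3}\,V^{-1}\sum_kg_k^2\ \langle\mathcal N_a\rangle ,$$
with spins summed. Multiply by $2E(C/E)^2$ and sum over dyadic $E\ge\delta$. By (5.3), this proves (5.11).

We now estimate the three remaining terms in (5.10).

*The commutator term.* Plane waves commute, so
$$[M_j,M_l^*]=[\bar M_j,\bar M_l^*]-[\bar M^0_j,\bar M_l^{0*}].$$
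For either compressed family,
$$d\Gamma([\bar M_j,\bar M_l^*])=\sum_q\Big(a^*(\bar M_j|q\rangle)\,a(\bar M_l|q\rangle)+a(\bar M_j^*|q\rangle)\,a^*(\bar M_l^*|q\rangle)\Big)-\delta_{jl}\|\bar M_j\|_{\rm HS}^2 .$$
Between $c_j^*$ and $c_l$, the first two terms are squares of the form (5.11). The third obeys the same bound, by the estimate on the matrix elements and (5.3). The commutator term is therefore negligible.

*The mixed term.* Write
$$c_j^*\beta_l^*\gamma_{lj}=c_j^*\gamma_{lj}\beta_l^*+c_j^*[\beta_l^*,\gamma_{lj}].$$
The operator $\gamma_{lj}^*$ has the form $\pm a^\#(\bar M_{pj}^\flat|l\rangle)$. Also $\sum_{p,l}e_p\|\beta_{pl}^*\Psi\|^2=\mathcal D$. By Cauchy–Schwarz, the first part contributes at most $\eta\mathcal D$ plus $\eta^{-1}$ times (5.11). The second part is a multiple of $c_j^*c_j$, by momentum conservation. Its total is at most
$$C\delta^{-1}\Big(V^{-1}\sum_kg_k\Big)^2\langle\mathcal N_a\rangle ,\tag{5.12}$$
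which is negligible.

*The exchange term.* Let $m=j+l-p$. If $p$ is a particle, then $\gamma_{lj}$ and $\gamma_{jl}$ are both nonpositive multiples of $a_m^*$. If $p$ is a hole, both are nonnegative multiples of $a_m$. So $\gamma_{jl}^*\gamma_{lj}\ge0$, and we may keep only the terms in which $m$ is active and on the same side as $p$. These equal
$$V^{-2}\,Y_{p-j}(e_p+e_j,e_m+e_l)\,Y_{p-l}(e_p+e_l,e_m+e_j)\,(1-c_m^*c_m).$$
The occupation numbers are again bounded by (5.12).

Let $V\to\infty$ and then $\alpha\to0$. Then $Y_k(\lambda,\lambda')/\alpha\to v(k)/(\lambda+\lambda')$ pointwise. Put $\mathcal E=e_p+e_m+e_j+e_l$. After adding the particle and hole contributions and symmetrizing, the weight $e_p$ becomes $\mathcal E/2$, and the spin sum gives a factor $2$. The limiting integrand is thus $v(p-j)v(p-l)/\mathcal E$, whose integral is $e_{2x}$. Fatou's lemma completes the proof of (5.9). ∎

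*Proof of Proposition 3.2.* Fix $\phi\in\mathcal B$. On its Fourier support we have $\omega_k=0$ and $g_k>0$. There we take $z_k=-V\overline{\hat\phi(k)}/g_k$, and elsewhere we take $z_k=-\omega_k\langle\rho_k\rangle$.

With this choice, the square in Lemma 5.2 contains the term $-\sum_k\hat\phi(k)\Pi_k$. On the support of $\hat\phi$, the constants on the two sides differ by
$$\frac V2\sum_k\frac{\chi_k(0)\,|\hat\phi(k)|^2}{\tau+g_k\chi_k(0)}\le\frac V2(1+\ell^{-1})\sum_k\chi(k)|\hat\phi(k)|^2 .$$
For the other $k$ we drop the nonnegative last term in Lemma 5.2. Together with Lemma 5.1, this gives
$$\langle T\rangle+\alpha\mathcal I(\Psi)\ge V\Big(e_{\rm GB}+\operatorname{av}(\phi b)-\frac{1+\ell^{-1}}2\sum_k\chi|\hat\phi|^2-o(\alpha^2)\Big)+\eta\langle K\rangle-C\alpha^cu^2V .$$
By Lemma 4.1(c), the last two terms are at least $V(\ell^{-5}\operatorname{av}F(b)-o(\alpha^2))$. Taking the supremum over $\phi$ finishes the proof. ∎

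## 6. Classical jellium in a deformable background

Fix a smooth radial function $0\le\theta\le1$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Let $\theta_\kappa$ be the Fourier multiplier $\theta(k/\kappa)$.

### 6.1. Long wavelengths

The next lemma improves Corollary 4.3 for slowly varying backgrounds. Its proof varies the energy along a vector field, as in the transport method of [14].

**Lemma 6.1.** *Let $0<\kappa\le1$, and let the cubic torus be large depending on $\kappa$. Suppose that $b$ has mean zero and Fourier support in $|k|\le\kappa$, and that $\|b\|_\infty$ is smaller than a suitable constant. Then every crystal satisfies*
$$\mathcal M(X,b)\ge\mathfrak m-C(\kappa+\|b\|_2)^{1/84}\,\|b\|_2 .$$

*Proof.* **An auxiliary problem.** For small $s>0$ let
$$\Phi(s)=\min\Big\{\mathcal M(X,\theta_\kappa h)+\frac{\|h\|_2^2}{2s}\ :\ X,\ |h|\le\epsilon\Big\},$$
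where the constant $\epsilon$ is so small that Lemma 4.2(i) applies. The potential $\varphi$ of a minimizer satisfies $|\theta_\kappa\varphi|\le C$. For small $s$ the constraint is therefore inactive, and $h=s\theta_\kappa\varphi$. It follows that $\Phi'(s)=-\frac12\|\theta_\kappa\varphi\|_2^2$ almost everywhere. By Corollary 4.3, $\Phi(0^+)\ge\mathfrak m$. We will prove
$$\|\theta_\kappa\varphi\|_2^2\le C(\kappa+s)^{1/21}.\tag{6.1}$$
Using $h=b$ as a trial function then gives
$$\mathcal M(X,b)\ge\mathfrak m-Cs(\kappa+s)^{1/21}-\|b\|_2^2/2s ,$$
and the choice $s=\|b\|_2(\kappa+\|b\|_2)^{-1/84}$ proves the lemma.

From now on, $X$ is the minimizer, $b=s\theta_\kappa^2\varphi$, and
$$\sigma=\nu-\rho_0-b=-\Delta\varphi/4\pi .$$
Put $R=\min(\kappa^{-1/7},s^{-1/3})$. We may assume that $R$ is large, since (6.1) is otherwise trivial. Let $\zeta$ be a fixed smooth radial probability density in the unit ball, dilated by $R$. Set $\zeta'=2\zeta-\zeta*\zeta$ and
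$$U=|x|^{-1}-\zeta'*|x|^{-1}.$$
Then $U$ is supported in $|x|\le2R$, and $\hat U=(1-\hat\zeta)^2v$.

**The local stress.** For a cube $Q$ of side $R^4$ and a matrix $A$ with $|A-1|\le1/10$, define
$$E_Q(A)=\frac1{2|Q|}\iint_{x\in Q,\ y\ne x}U(A(x-y))\,\sigma(dx)\,\sigma(dy).$$
The kernel $U(A\,\cdot)$ and its first two $A$-derivatives are $O(|x|^{-1})$, and their Laplacians are $O(|x|^{-3})$. For $|x-y|\ge1$, integrate by parts using $\sigma=-\Delta\varphi/4\pi$. Lemma 4.2 then gives $\|E_Q\|_{C^2}\le C\log R$.

We claim that
$$E_Q(A)\ge\mathfrak m\,(\det A)^{-1/3}-C/R .\tag{6.2}$$
Keep the nuclei in $Q$ at distance at least $1$ from its boundary, and repeat them periodically. Add the constant neutralizing background $\rho'$, and call the total charge $\sigma'$. Testing $\sigma$ against $1_Q$, smoothed at unit scale, shows that $\rho'=\rho_0+O(R^{-3})$.

Replacing $\sigma$ by $\sigma'$ changes $E_Q(A)$ by $O(1/R)$. Indeed, the layer of width $CR$ along the boundary is a fraction $O(R^{-3})$ of $Q$, and each point interacts with strength $O(R^2)$. The change of the background contributes $O(R^{-3}R^2)$.

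Now push $\sigma'$ forward by $A$, and let $b'$ be the convolution of the result with $\zeta$. The same smoothing of $1_Q$ shows that $|b'|\le C/R$. Since $\hat U=(1-\hat\zeta)^2v$, the $U$-energy of the deformed crystal is its Coulomb energy with background perturbation $b'$. The self-energies differ only by $O(1/R)$ per volume. Apply Corollary 4.3, rescaled to the density $\rho'/\det A$, on a large cover of the deformed torus. Together with (1.2) and the Jacobian $\det A$, this proves (6.2).

On the other hand, the average of $E_{Q+z}(1)$ over $z$ is $\mathcal M(X,b)+O(1/R)$. On a large torus this is at most $\mathfrak m+C/R$, because $\mathcal M(X,b)\le\Phi(s)\le\min\mathcal M$.

The function $f(A)=E_{Q+z}(A)-\mathfrak m(\det A)^{-1/3}+C/R$ is nonnegative and has $C^2$ norm at most $C\log R$. Hence $|\nabla f(1)|^2\le Cf(1)\log R$. The stress $\mathcal T(z)=\nabla_AE_{Q+z}(1)$ is thus almost constant:
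$$\big\|\mathcal T+\tfrac{\mathfrak m}3\,\mathrm{Id}\big\|_2\le CR^{-1/3}.\tag{6.3}$$

**Balance of forces.** Let $\xi=\nabla\Delta^{-1}\theta_\kappa^2\varphi$. By the Calderón–Zygmund and Bernstein inequalities, $\|\nabla\xi\|_5\le C$ and $\|\nabla^2\xi\|_5\le C\kappa$.

The force on each nucleus vanishes. Test this against $\xi$ and use $\varphi=U*\sigma+\zeta'*\varphi$. We obtain
$$\rho_0\int\varphi\operatorname{div}\xi=\frac12\iint_{x\ne y}(\xi(x)-\xi(y))\cdot\nabla U(x-y)\,\sigma(dx)\sigma(dy)+\int\sigma\,\xi\cdot\nabla(\zeta'*\varphi)+\int b\,\xi\cdot\nabla\varphi .\tag{6.4}$$
The left side equals $\rho_0V\|\theta_\kappa\varphi\|_2^2$.

For an even kernel $\mathsf h$, symmetrization and Hölder's inequality give
$$\big|\operatorname{av}\big(\varphi\,\xi\cdot\nabla(\mathsf h*\varphi)\big)\big|\le\|\nabla\xi\|_5\,\|\varphi\|_{5/2}^2\int|x||\nabla\mathsf h| .$$
In the last two terms of (6.4), insert $\sigma=-\Delta\varphi/4\pi$ and integrate by parts. Apply this bound with $\mathsf h=\Delta\zeta'$ and with the kernel of $s\theta_\kappa^2$. The other terms so produced contain derivatives of $\xi$ and are bounded directly. The total is $O(R^{-2}+\kappa+s)V$.

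The first term on the right of (6.4) differs from $\int\mathcal T:\nabla\xi$ by at most $CR^6\kappa V$. To see this, note that the kernel $|x||\nabla U|$ has mass $O(R^2)$. Moreover, $\xi$ is band-limited and $R^4\le1/\kappa$, so the oscillation of $\nabla\xi$ at distance $CR^4$ has average $O(R^4\kappa)$.

Since $\int\operatorname{div}\xi=0$, the estimate (6.3) now gives $\|\theta_\kappa\varphi\|_2^2\le CR^{-1/3}$. This is (6.1). ∎

### 6.2. The screening energy

*Proof of Proposition 3.3.* **First step: a minimizer.** The left side attains its minimum $\mathcal F$ at some pair $(X,b)$. Indeed, it is coercive and convex in $b\in L^{5/3}$, the potential $\varphi_X\in L^{5/2}$ is continuous in $X$, and $\mathcal M$ diverges at collisions.

The supremum defining $\mathcal J$ is that of a strictly concave function over a compact convex set. So $\mathcal J$ is differentiable, with gradient some $\phi_*\in\mathcal B$. The Euler–Lagrange equation is
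$$F'(b)=\alpha\ell^6(\varphi_{X,b}+\mu)-\ell^6\phi_* .$$
Lemma 4.2(ii) applies and gives $|b|\le\alpha^{1/2}(1+d^{-3/2})$. Comparison with $b=0$ and (1.2) give $\mathcal M(X,b)\le\mathfrak m+\alpha$.

Put $b_<=\theta_rb$ and $\varphi=\varphi_{X,b_<}$. The kernel of $(1-\theta_r)G$ is bounded by $C|x|^{-1}(1+r|x|)^{-4}$. Therefore
$$|\varphi|\le C(1+1/d),\qquad\|b_<\|_\infty\le C\alpha^{1/2},\qquad\mathcal M(X,b_<)\le\mathfrak m+C\alpha^{1/2}.\tag{6.5}$$
Splitting $b$ at $|b|=1$ also gives $\|b_<\|_2^2\le C\operatorname{av}F(b)$.

**Second step: removing the background.** By (3.1) and Lemma 6.1,
$$\mathcal M(X,b)\ge\mathfrak m-Cr^{1/84}\|b_<\|_2-\operatorname{av}\big(b\,(1-\theta_r)\varphi\big).$$
The function $\phi=\alpha(\theta_\Lambda-\theta_r)\varphi$ is bounded by $C\alpha\Lambda$, so it lies in $\mathcal B$. We use it as a test function in $\mathcal J(b)$. The remainder $\psi=(1-\theta_\Lambda)\varphi$ satisfies $\|\psi\|_2^2\le C/\Lambda$ and $\|\psi\|_{5/2}\le C$, because the nuclei are separated.

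The Legendre transform of $F$ is at most $C(t^2+|t|^{5/2})$. So the term $\ell^{-6}\operatorname{av}F(b)$ absorbs both $\alpha\operatorname{av}(b\psi)$ and $C\alpha r^{1/84}\|b_<\|_2$, at a cost $o(\alpha^2)$. We conclude that
$$\mathcal F\ge\alpha\mathfrak m-\frac{\alpha^2}2\sum_{|k|\ge r}\chi(k)|\hat\varphi(k)|^2-o(\alpha^2).\tag{6.6}$$
The sum is at most $C$. It remains to show that half of it is at most $\mathfrak s+o(1)$.

**Third step: small momenta.** Fix a small $\kappa>0$, and let $\psi'=(\theta_\kappa-\theta_{r/2})\varphi$. Apply Lemma 6.1 to $b_<+r^3\psi'$. By (3.1) and (6.5),
$$r^3\operatorname{av}(\varphi\psi')\le C\alpha^{1/2}+Cr^4+C(\kappa+r)^{1/84}r^3 .$$
Hence
$$\sum_{r\le|k|\le\kappa}|\hat\varphi(k)|^2\le C\kappa^{1/84}+o(1).$$

Choose a radial $\mathsf R\in C_c^\infty(\mathbb R^3\setminus0)$ with $0\le\mathsf R\le\chi$, and with $\chi-\mathsf R\le\kappa$ on $|k|\ge\kappa$. Put $\mathcal Q(X)=\frac12\sum_k\mathsf R(k)|\hat\varphi_X(k)|^2$. For small $\alpha$ we have $\hat\varphi=\hat\varphi_X$ on the support of $\mathsf R$. Half the sum in (6.6) is therefore at most
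$$\mathcal Q(X)+C\kappa^{1/84}+o(1).$$

**Fourth step: a ground sequence.** Let $t=\alpha^{1/4}$, and let $b_t$ have Fourier coefficients $t\,\mathsf R\,\hat\varphi$. Both $b_t$ and $G*b_t$ are $O(t)$ uniformly. Let $X'$ minimize $\mathcal M(\cdot,b_t)$. By Lemma 4.2(i), $X'$ is $M$-regular with $M$ independent of $\alpha$.

Corollary 4.3, (3.1) and (6.5) give
$$\mathcal M(X',b_t)\le\mathcal M(X,b_<+b_t)+C\alpha^{1/2}\le\mathfrak m-2t\,\mathcal Q(X)+O(t^2).$$
By Cauchy–Schwarz, the left side is at least $\mathcal M(X')-t\mathcal Q(X')-t\mathcal Q(X)$. Thus
$$0\le\mathcal M(X')-\mathfrak m\le t\big(\mathcal Q(X')-\mathcal Q(X)\big)+O(t^2).$$
Along any sequence $\alpha\to0$, the crystals $X'$ therefore form a ground sequence, and
$$\limsup\mathcal Q(X)\le\limsup\mathcal Q(X')\le\mathfrak s .$$
Letting $\kappa\to0$ completes the proof. ∎
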